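\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\tc}{tc}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\reg}{reg}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title{Stable Connected Components of the Moduli Space of Curves with a Wild Group Action}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an arbitrary finite group $G$, we classify up to stabilization the connected components of the moduli space of curves with a $G$-action in odd characteristic $p$. No restriction is placed on the ramification. A stable component is determined by the representation of $G$ on $\ell$-adic cohomology, by the number of branch points in each of finitely many classes of inertia groups, and by an element of the prime-to-$p$ part of the Bogomolov multiplier of $G$. For a $p$-group the representation alone suffices, and the classification also holds among covers of the projective line. This is a wild analogue of the Conway--Parker theorem, and a stable version, for all finite groups, of Dang's connectedness theorem for Artin--Schreier curves.
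\end{abstract}

\section{Introduction}

Fix an algebraically closed field $k$ of odd characteristic $p$ and a finite group $G$. A \emph{$G$-curve} is a smooth projective curve with an action of $G$ that is free on a dense open set. Connected $G$-curves of genus $g$ have a moduli stack $\mathcal M_g(G)$, and we write $Y\sim Y'$ when $Y$ and $Y'$ lie in the same connected component. If $G=\Z/p$ and $Y/G=\PP^1$, then $Y$ is an Artin--Schreier curve. Pries and Zhu \cite{PZ} found the irreducible components of the moduli space of these curves, and their number is unbounded. Dang \cite{Da1} proved that the space is nevertheless connected for large $g$, because wild branch points can merge and split in smooth families. It can be disconnected for small $g$ \cite{Da1,Da2}. For $G=\Z/p^n$, Dang and Hippold \cite{DH} determined the irreducible components and found disconnected spaces of arbitrarily large genus.

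Over $\mathbb C$ there is an answer for all groups, provided that one stabilizes by adding branch points or handles. It is due to Conway and Parker for covers of the line (see \cite{FV,Wo}), to Livingston and to Dunfield and Thurston for free actions \cite{Li,DT}, and to Catanese, L\"onne and Perroni in general \cite{CLP}. These topological results carry over to $k$ when $p\nmid |G|$. In this paper we give the stable classification over $k$ for every $G$.

Given connected $G$-curves $Y$ and $A$, glue a free orbit of $Y$ to a free orbit of $A$ and smooth the nodes equivariantly. The result $Y\#A$ is well defined up to $\sim$. We call $Y$ and $Y'$ \emph{stably equivalent} if $Y\#A\sim Y'\#A$ for some $A$.

One invariant is the representation $H^1(Y,\mathbb Q_\ell)$, where $\ell\ne p$. Inertia groups are not invariant, but part of them survives. A \emph{tame pair} $(I,\theta)$ is a subgroup $I\le G$ with a nontrivial character $\theta\colon I\to k^\times$ whose kernel $P$ is a $p$-group. Let $\F_\theta\subset k$ be the field generated by $\theta(I)$, with $I$ acting through $\theta$. We identify conjugate pairs. We also identify $(I,\theta)$ with $(I',\theta|_{I'})$ whenever $I'\le I$ satisfies
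\begin{equation}\label{move}
I'P=I,\qquad P':=I'\cap P\trianglelefteq I,\qquad P/P'\cong\F_\theta\ \text{ as $I$-modules}.
\end{equation}
The resulting equivalence classes are the \emph{tame classes} of $G$. A branch point whose inertia group is not a $p$-group has a tame class, with $\theta$ the action on the tangent line. Let $\tc(Y)$ be the formal sum of the tame classes of the branch points of $Y\to Y/G$.

Finally, let $B_0(G)$ be the Bogomolov multiplier in its homological form: the quotient of $H_2(G,\Z)$ by the images of the groups $H_2(H,\Z)$ with $H\le G$ abelian. Let $B_0(G)_{p'}$ be its prime-to-$p$ part.

\begin{theorem}\label{main}
Stably equivalent connected $G$-curves $Y,Y'$ satisfy
\[H^1(Y,\mathbb Q_\ell)\cong H^1(Y',\mathbb Q_\ell)\ \text{ as $G$-modules},\qquad \tc(Y)=\tc(Y').\]
Conversely, to any two connected $G$-curves satisfying these conditions one can attach an element $b(Y,Y')\in B_0(G)_{p'}$ which vanishes if and only if they are stably equivalent. One has $b(Y,Y'')=b(Y,Y')+b(Y',Y'')$, and every element of $B_0(G)_{p'}$ occurs.
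\end{theorem}

The group $B_0(G)_{p'}$ vanishes if the Sylow subgroups of $G$ at the primes other than $p$ are abelian, and also if $G$ is simple \cite{Ku}. For such $G$, the part of $\mathcal M_g(G)$ with given $H^1$ and $\tc$ becomes connected after stabilization. For $p$-groups we can keep the quotient curve rational.

\begin{theorem}\label{mainp}
Let $G$ be a $p$-group, and let $Y,Y'$ be connected $G$-covers of $\PP^1_k$. There is a connected $G$-cover $A$ of $\PP^1_k$ with $Y\#A\sim Y'\#A$ if and only if $H^1(Y,\mathbb Q_\ell)\cong H^1(Y',\mathbb Q_\ell)$ as $G$-modules.
\end{theorem}

\begin{remark}
We do not bound the genus of $A$, whereas \cite{Da1} gives an explicit range for $\Z/p$. In Theorem \ref{main} the curve $A/G$ may have positive genus, as in \cite{CLP}. We do not treat $p=2$, where Proposition \ref{cyclic} and the list of Brauer relations in \S\ref{secp} both change.
\end{remark}

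The central problem is to compute the group $\Lambda(G)$ generated by germs of $G$-covers modulo smooth deformations. For $\Z/p$ this follows from deformations of the kind constructed in \cite{PZ,Da1}. For a general group we have no equations to work with. Instead we show that every \emph{semistable degeneration} of a cover produces \emph{smooth} deformations, by substituting suitable functions for the uniformizer of the base (Theorem \ref{branch}). The resulting formalism is modelled on Hurwitz trees \cite{He,BW,Da2}, with classes in $\Lambda(G)$ in place of conductors and Artin characters. For a $p$-group it shows that $\Lambda(G)$ is a quotient of the Burnside ring, and the Tornehave--Bouc theorem leaves two relations to check. A transfer argument then passes from germs to curves.

The paper is organized as follows. Section \ref{secmoduli} defines $\Lambda(G)$ and its global counterpart. Section \ref{secrel} collects relations in $\Lambda(G)$. Theorems \ref{main} and \ref{mainp} are proved in Section \ref{secconn}. The construction behind Theorem \ref{branch} is deferred to Section \ref{sectech}.

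\section{Moduli space of $G$-curves}\label{secmoduli}

The letters $\kappa,\kappa'$ denote algebraically closed extensions of $k$ of cardinality at most $|k|^{\aleph_0}$. Curves and covers may be defined over any of them.

\subsection{Local Covers}

A \emph{local $G$-cover} $T$ is a $G$-torsor over $\kappa((x))$. Its normalization over $\kappa[[x]]$ is a $G$-orbit of formal discs $\spec\kappa[[y]]$. The stabilizer $I$ of one disc is the inertia group, and its action on the tangent line is the \emph{tangent character}. For $1\ne g\in I$ put $i(g)=\ord_y(gy-y)$. Let $\Art(T)$ be the Artin character of $I$, induced to $G$, and put
\[\delta(T)=\frac1{|I|}\sum_{1\neq g\in I}i(g)=\frac{\Art(T)(1)}{|G|}.\]

Let $h\in\kappa[[t,x]]$ be prime to $t$. A $G$-torsor over $\kappa[[t,x]][1/h]$ gives a local cover $T_0$ at $t=0$. It also gives a local cover $T_a$ over $\overline{\kappa((t))}$ at each zero $a$ of $h$ in the open unit disc. We call the torsor a \emph{deformation} if its normalization over $\kappa[[t,x]]$ is a disjoint union of copies of $\spec\kappa[[t,y]]$.

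Let $\Lambda(G)$ be the abelian group generated by symbols $[T]$ with the following relations. The symbol is unchanged by isomorphisms, changes of the parameter $x$ and extensions of $\kappa$. It is zero for the trivial torsor. For every deformation, $[T_0]=\sum_a[T_a]$. For $H\le G$ there are maps $\Ind_H^G$ and $\Res^G_H$, given by inducing and restricting the action on the union of discs. We usually omit $\Ind$ from the notation.

The next lemma is the different criterion \cite[I.3.4]{GM}.

\begin{lemma}\label{diff}
\begin{enumerate}[label=(\alph*)]
\item A $G$-torsor over $\kappa[[t,x]][1/h]$ satisfies $\delta(T_0)\le\sum_a\delta(T_a)$. If equality holds, then $[T_0]=\sum_a[T_a]$.
\item Let $S\subset\A^1$ be open. For a $G$-torsor over $\mathcal O(S)((x))$, the value of $\delta$ is largest on the geometric generic fiber, and all fibers with this value have the same class.
\end{enumerate}
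\end{lemma}

\begin{proof}
After a finite extension of $\kappa((t))$, the normalization $B$ of $\kappa[[t,x]]$ in the torsor has smooth generic fiber. It is a free module, and its discriminant has $|G|\sum\delta(T_a)$ zeros. By Weierstrass preparation this is the order of the discriminant of $B/t$. That order exceeds $|G|\delta(T_0)$ by twice the colength of $B/t$ in its normalization. This proves (a). For (b), apply (a) with $h=x$ at each point of $S$.
\end{proof}

\begin{lemma}\label{invariants}
$\Art$ and $\tc$ define homomorphisms on $\Lambda(G)$.
\end{lemma}

\begin{proof}
Consider a deformation, with the inertia group $I$ of $T_0$ acting on $\kappa[[t,y]]$. For $\Art$, apply Weierstrass preparation to $gy-y$. For $\tc$, we may assume that $I=P\rtimes M$, with $P$ a $p$-group and $M\neq1$ cyclic of order prime to $p$, and that $M$ acts linearly on $y$. Each nontrivial element of $M$ fixes only $y=0$. So all points outside the orbit of $0$ have $p$-groups as stabilizers.

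Let $I_r$ and $I_{r-}$ be the stabilizers of the discs $|y|\le r$ and $|y|<r$. The group $P\cap I_r$ acts on the reduction of the closed disc by translations, with kernel $P\cap I_{r-}$. Its image is stable under $\theta(M)$, so it is an $\F_\theta$-vector space. Hence $I_r$ and $I_{r-}$ are linked by steps of the form \eqref{move}. As $r$ decreases from $1$ to $0$, these steps lead from $I$ to the stabilizer of $0$.
\end{proof}

By \cite{Ha} and \cite[Theorem 1.4.1]{Ka}, a local cover with inertia group $P\rtimes M$ is induced from the germ at infinity of a connected $M$-equivariant $P$-torsor over $\A^1$, where $M$ acts on $\A^1$ by scalars. We call the completion of this torsor an \emph{HKG curve}. The Deuring--Shafarevich formula shows that it has $p$-rank $0$. The same formula shows that an automorphism of order $p$ of a curve of $p$-rank $0$ has exactly one fixed point.

\subsection{Stable Equivalence}

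A \emph{nodal $G$-curve} is a projective nodal curve, possibly smooth or disconnected, on which $G$ acts freely at the nodes and on a dense open set. We use the local-global principle \cite{BMe,BMa} in the following form: any deformation of $Y/G$, together with deformations of the local covers at the branch points, comes from a deformation of $Y$. In particular, the versal deformation ring of $Y$ has the form $B[[t_1,\dots,t_r]]$, where $t_j$ smooths the $j$-th orbit of nodes. The complement of $t_1\cdots t_r=0$ is dense and connected. So each connected component of the stack of connected nodal $G$-curves contains exactly one connected component of its locus of smooth curves.

Let $\Gamma(G)$ be the abelian group generated by symbols $[Y]$, for nodal $G$-curves $Y$, with the following relations. The symbol is additive in disjoint unions. It is unchanged by normalization and by extension of $\kappa$, and constant in flat families over connected bases. It is zero on trivial covers $G\times X$. Define $\Gamma_0(G)$ in the same way, using only curves for which each connected component of $Y/G$ has arithmetic genus $0$. Summing the local covers gives a homomorphism $\loc\colon\Gamma(G)\to\Lambda(G)$, and likewise for $\Gamma_0(G)$.

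\begin{lemma}\label{stable}
Every element of $\Gamma(G)$ is a difference of classes of connected $G$-curves. Two connected $G$-curves are stably equivalent if and only if they have the same genus and the same class. Two connected $G$-covers $Y,Y'$ of $\PP^1$ with the same class in $\Gamma_0(G)$ satisfy $Y\#A\sim Y'\#A$ for a connected $G$-cover $A$ of $\PP^1$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the set of connected $G$-curves modulo $\sim$. If $A$ and $Y/G$ are connected, the ways of gluing $Y$ to $A$ along a free orbit form an open subset of the irreducible variety $(A\times Y)/G$. So $A\#Y\in\Pi$ is well defined. Similarly, gluing two free orbits of $A$ gives a well defined $A^+\in\Pi$, whose genus is that of $A$ plus $|G|$. Thus $\Pi$ is a commutative semigroup, and $(A\#B)^+=A^+\#B$. Let $\Pi'$ be the group completion of its quotient by the relations $A^+=A$.

Attach a nodal $G$-curve $Y$ to a connected $A$ so as to get a connected curve $Y\cup A$, and send $Y$ to $(Y\cup A)-A\in\Pi'$. One can build $Y\cup A$ from $A$ by attaching one orbit of components at a time, and then creating the remaining nodes. So this element depends only on the normalization of $Y$, and it is additive. It is constant in families. It vanishes on trivial covers, since every curve lies in a connected family containing a union of lines and $A\#(G\times\PP^1)\sim A$. We obtain an inverse to the evident map $\Pi'\to\Gamma(G)$.

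Hence $[Y]=[Y']$ means that, for some $A$, the curves $Y\#A$ and $Y'\#A$ become equivalent after several operations $+$ on each. If the genera agree, the two numbers of operations agree, and we absorb them into $A$. The proof for $\Gamma_0(G)$ is the same, without the operation $+$.
\end{proof}

\section{Relations among local covers}\label{secrel}

\subsection{Artin--Schreier Covers}

The conductor of a local $\Z/p$-cover is its ramification jump plus one. By Lemma \ref{diff}(b), all covers of conductor $e$ have the same class $[e]$. The equation $y^p-y=f$ gives the following relations:
\begin{align}
f&=x^{1-e}(x-t)^{-p}, & [e+p]&=[e]+[p],\label{f1}\\
f&=\Big(\frac{x}{2-e}-\frac{t}{1-e}\Big)x^{1-e}(x-t)^{-p}, & [e+p-1]&=[e]+[p-1],\label{f2}\\
f&=x^{-p}(x^2-t^2)^{-1}, & [p+3]&=[p-1]+2[2].\label{f3}
\end{align}
Here $e\not\equiv1\pmod p$, and in \eqref{f2} also $e\not\equiv2$; there $df=x^{-e}(x-t)^{1-p}dx$. In each case the generic conductors are at most those listed, so Lemma \ref{diff} forces equality. The first relation is due to Pries and Zhu, and the other two are cases of \cite[Theorem 3.7]{Da1}.

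\begin{proposition}\label{cyclic}
There is a class $\tau\in\Lambda(\Z/p)$ with $[e]=e\tau$ for every conductor $e$.
\end{proposition}

\begin{proof}
Put $\tau=[p]-[p-1]$. For $3\le e\le p$, relations \eqref{f1} and \eqref{f2} give $[e]-[e-1]=\tau$. Relations \eqref{f1} and \eqref{f3} give $[3]+\tau=2[2]$, so $[2]=2\tau$. Now use \eqref{f1}.
\end{proof}

\subsection{Central Twists}

In this subsection $G$ is a $p$-group, $Z$ is a central subgroup of order $p$, and $\tau_Z$ is the class $\tau$ for $Z$. We write $T*f$ for the twist of a $G$-torsor $T$ by the $Z$-torsor $y^p-y=f$. Over an affine scheme of characteristic $p$ we have $H^2(-,\Z/p)=0$. So every $G/Z$-torsor lifts to $G$, and any two lifts differ by a twist.

Let $e\ge2$ and $e\not\equiv1\pmod p$. If the upper jumps of $T$ are at most $e-1$, the conductor-discriminant formula gives
\begin{equation}\label{level}
\delta(T)\le \delta(T/Z)/p+(1-1/p)e.
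\end{equation}
Equality holds exactly when $Z$ lies in the upper ramification group $I^{e-1}$. In that case we say that $T$ has \emph{level} $e$ for $Z$.

\begin{proposition}\label{inflation}
There is a homomorphism $\iota_Z\colon\Lambda(G/Z)\to\Lambda(G)$ such that
\[[T]=\iota_Z[T/Z]+e\tau_Z\]
whenever $T$ has level $e$. It inflates Artin characters, and it commutes with induction from subgroups containing $Z$.
\end{proposition}

\begin{proof}
A local $G/Z$-cover has lifts of every large level. Two lifts of level $e$ differ by a twist $f$ with a pole of order at most $e-1$. By \eqref{level} and Lemma \ref{diff}(b), applied to $T*tf$, they have the same class.

Twist a lift of level $e$ by the function in \eqref{f1} or \eqref{f2}. The special fiber has level $e+p$ or $e+p-1$. By \eqref{level} and Lemma \ref{diff}(a), the generic fiber has level $e$ at $x=0$, and $[T]-e\tau_Z$ takes the same value at the two levels. Any two levels lead to a common one by such steps. So $[T]-e\tau_Z$ depends only on $T/Z$.

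It remains to check the relation given by a deformation of $G/Z$-covers. We may take $h$ to be a distinguished polynomial of degree $d\geq1$, with roots $a$ of multiplicities $d_a$. Lift the torsor to $G$ and twist it by $x/h^{pm}$, with $m$ large. Then $T_0$ has level $pmd$ and $T_a$ has level $pmd_a$. Lemma \ref{diff}(a) gives $[T_0]=\sum[T_a]$, as required. The last assertions follow from the defining formula.
\end{proof}

\begin{proposition}\label{tau}
There are classes $\tau_G\in\Lambda(G)$, for all $p$-groups $G$, such that $\tau_1=0$ and $\tau_G=\iota_Z\tau_{G/Z}+\tau_Z$ for every $Z$. They have the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\Art(\tau_G)=\reg_G-1$, and $\iota_Z\tau_{H/Z}=\tau_H-\tau_Z$ for $Z\le H\le G$.
\item Suppose all upper jumps of $T$ are integers prime to $p$. Refine the ramification filtration to a chief series $1=H_0<\dots<H_r=I$, and let $s_j$ be the largest jump with $H_j\le I^{s_j}$. Then $[T]=\sum_j(s_j+1)(\tau_{H_j}-\tau_{H_{j-1}})$.
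\item If $E\cong(\Z/p)^2$, then $p\tau_E=\sum_Z\tau_Z$, the sum being over the subgroups of order $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
We show by induction that the formula for $\tau_G$ does not depend on $Z$. Two choices of $Z$ span a central subgroup $E\cong(\Z/p)^2$. Let $S_e$ be a local $E$-cover all of whose nontrivial characters have conductor $e$. For every $Z<E$ of order $p$, Proposition \ref{inflation} gives
\[\iota_Z\tau_{E/Z}+\tau_Z=[S_3]-[S_2],\qquad \iota_Z\iota_{E/Z}[T/E]=[T*S_e]-[S_e]\quad(e\gg0).\]
So $\iota_Z\tau_{G/Z}+\tau_Z=\iota_Z\iota_{E/Z}\tau_{G/E}+\iota_Z\tau_{E/Z}+\tau_Z$ is the same for all these $Z$. Parts (a) and (b) follow by induction from Proposition \ref{inflation}.

For (c), identify the character group of $E$ with $\F_{p^2}$, and consider the $E$-torsor given by
\[y_\chi^p-y_\chi=\frac{\chi x^2/2-\chi^ptx}{(x^{p+1}-t^{p+1})^p}\qquad(\chi\in\F_{p^2}).\]
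At $t=0$ each $\chi\ne0$ has conductor $p^2+p-1$. On the generic fiber its conductor is at most $p-1$ at $x=\chi^{p-1}t$, and at most $p$ at the other $p$ poles. By Lemma \ref{diff} these are equalities. Part (b) now gives
\[(p^2+p-1)\tau_E=\sum_Z\big((p-1)\tau_E+\tau_Z\big).\qedhere\]
\end{proof}

\subsection{Semistable Degenerations}

Let $G$ be arbitrary again. Put $R=\kappa[[\pi]]$ and $K=\kappa((\pi))$, and let $Y$ be a $G$-curve over $K$ with $Y/G=\PP^1$. A \emph{model} of $Y$ is a semistable $R$-model $\mathcal Y$ with $G$-action such that:
\begin{itemize}
\item the ramification points are rational and specialize to distinct smooth points, called \emph{marked} points;
\item the components of the special fiber are smooth, and no element of $G$ interchanges the two branches at a node.
\end{itemize}
Models exist after a finite extension of $K$, which we make without comment. Quotients of $\mathcal Y$ by subgroups of $G$ are semistable \cite[Appendice]{Ra}.

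Nodes and marked points are called \emph{special}. The stabilizer of a point $y$ is $G_y$. For a component $C$ of the special fiber, $D_C$ is its stabilizer and $N_C$ is the kernel of the action of $D_C$ on $C$. The group $N_C$ is a $p$-group, since elements of order prime to $p$ can be linearized. Fix a multiple $Q$ of $p|G|$.

\begin{theorem}\label{branch}
To each component $C$ and special point $y\in C$ one can attach a class $c(C,y)\in\Lambda(G)$. It depends only on the $G$-orbit of $(C,y)$, and it does not change when $K$ is extended or the model is refined. Moreover:
\begin{enumerate}[label=(\alph*)]
\item There are local covers $\Theta_1,\Theta_2,\dots$ with inertia group $G_y$ and a class $\nu_C$ induced from $N_C$ such that $[\Theta_j]=c(C,y)+j\nu_C$. The $\Theta_j$ are compatible with quotients by normal subgroups of $G$, and their tangent character is that of $C$ at $y$. For $1\ne g\in G_y$ they satisfy
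\[i(g)=m_g(y)+jQ|G_y|\,b_g,\]
with integers $m_g(y)$ and $b_g$. If $g\in D_C\setminus N_C$, then $b_g=0$, all fixed points of $g$ on $C$ are special, and the $m_g(y)$ are their multiplicities. If $1\neq g\in N_C$, then $b_g>0$ and $\sum_ym_g(y)=2-2g_C$.
\item If $y$ is marked, $c(C,y)$ is the class of the local cover of $Y$ at the corresponding ramification point. If $N_C=1$, it is the class of the local cover of $C$ at $y$.
\item Suppose $C$ is rational and $D_C$ fixes a node $y_0$, where $C$ meets $C'$. Let $y_1,\dots,y_r$ represent the $D_C$-orbits of the other special points of $C$. Then
\[c(C',y_0)=\sum_{j=1}^rc(C,y_j).\]
\end{enumerate}
\end{theorem}

\begin{proof}
See \S\ref{sectech}.
\end{proof}

By (a), $c(C,y)=2[\Theta_j]-[\Theta_{2j}]$. So $c(C,y)$ is induced from a class in $\Lambda(G_y)$ whose Artin character has value $-m_g(y)$ at $g\neq1$.

\begin{corollary}\label{degeneration}
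Suppose $G$ is a $p$-group.
\begin{enumerate}[label=(\alph*)]
\item If $C$ is rational and $y$ is its only special point, then the upper jumps of the $\Theta_j$ are integers congruent to $1$ modulo $p$, and $c(C,y)=2\tau_{G_y}$.
\item If $C$ and $C'$ meet at $y$, then $c(C,y)+c(C',y)=2\tau_{G_y}$.
\item If $Y$ is an HKG curve with group $G$ and local cover $T$, then
\[[T]-2\tau_G=\sum_{C}\Big(\sum_yc(C,y)-2\tau_{D_C}\Big).\]
Here $C$ runs over the $G$-orbits of non-rational components, and $y$ over the $D_C$-orbits of special points of $C$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) We have $m_g(y)=2$ for all $g\ne1$, so the lower jumps of $\Theta_j$ are the numbers $1+jQ|G_y|b_g$. Thus the ramification subgroups do not depend on $j$, and each upper jump has the form $1+jQs$ with $s\in\Z$ independent of $j$. Apply Proposition \ref{tau}(b) to $2[\Theta_1]-[\Theta_2]$.

(b) After extending $K$, insert a rational component $C_1$ meeting $C$ at $y$ and $C'$ at $y'$. The $p$-group $G_y$ fixes two points of $C_1$, so it acts trivially on $C_1$. Blow up the orbit of a third point $y''\in C_1$, and let $C_2$ be the new component at $y''$. Theorem \ref{branch}(c) for $C_2$ gives $c(C_1,y'')=0$. For $C_1$ and each of its three nodes, it then gives
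\[c(C,y)=c(C_1,y'),\quad c(C',y')=c(C_1,y),\quad c(C_2,y'')=c(C_1,y)+c(C_1,y').\]
Now apply (a) to $C_2$.

(c) Since $Y$ has $p$-rank $0$, the dual graph of the special fiber is a tree. Blow up the marked point and take the new component as the root. For every other component, $D_C$ is the stabilizer of the node leading to the root. By (b) and Theorem \ref{branch}(b), the formula holds with $C$ running over all orbits of components. By (b) and Theorem \ref{branch}(c), the rational components contribute zero.
\end{proof}

\begin{example}
Let $1<s<n$ be prime to $p$. The curve $y^p-y=X^s+\pi X^n$ degenerates to $y^p-y=X^s$ together with $n-s$ copies of $y^p-y=w^2$. The formula reads $(n-1)\tau=(s-1)\tau+(n-s)\tau$.
\end{example}

\section{Stable connectedness}\label{secconn}

\subsection{Case of Local Covers with a $p$-Group}\label{secp}

Let $G$ be a $p$-group and $Z$ a central subgroup of order $p$. Let $Y$ be an HKG curve over $K$ with group $G$ and positive genus. The stable model of $(Y,\infty)$ is a model in our sense: its dual graph is a tree, and $G$ fixes the marked point.

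\begin{lemma}\label{ends}
Suppose $Z$ stabilizes every non-rational component of the stable model and acts nontrivially on it. Then each of these components has exactly one special point.
\end{lemma}

\begin{proof}
By stability, each special point of such a component $C$ is the marked point, leads to it, or leads to another non-rational component. So it is fixed by $Z$. Since $C$ has $p$-rank $0$, there is only one such point.
\end{proof}

We need one explicit family. Let $\Phi(w)=\sum_{j=0}^ra_jw^{p^j}$, with $r\ge1$ and $a_r\ne0$. The curve $z^p-z=w\Phi(w)$ has genus $p^r(p-1)/2$. The translation $w\mapsto w+a$ lifts to it if and only if $a$ is a root of
\[\Phi^*(w)=\Phi(w)^{p^r}+\sum_j(a_jw)^{p^{r-j}}.\]
The lifts form an extraspecial group $\mathcal G$ of order $p^{2r+1}$ and exponent $p$, whose center $Z$ is generated by $z\mapsto z+1$ \cite[\S13]{GV}.

Replace $\Phi$ by $\Phi+\lambda w$. The highest and lowest coefficients of $\Phi^*$ do not change, so these groups form a finite \'etale group scheme over the $\lambda$-line. Over a connected \'etale Galois cover of the line we get a smooth family of $\mathcal G$-curves. For $G\le\mathcal G$, the class of the local $G$-cover at infinity is constant in this family.

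\begin{lemma}\label{quadratic}
At a place above $\lambda=\infty$, the stable model has $p^r$ non-rational components. They are permuted transitively by $\mathcal G$, each is isomorphic to $z^p-z=w^2$, and each has one special point. The stabilizer of each is the preimage of the group $L$ of roots of $\Phi^*$ with $|w|<1$, and it acts on the component through $Z$.
\end{lemma}

\begin{proof}
The Newton polygon of $\Phi^*$ shows that $p^r$ roots satisfy $|w|<|\lambda|^{-1}$ and that the others satisfy $|w|>1$. Over the disc $|w|\le|\lambda|^{-1/2}$ the cover reduces to $z^p-z=w^2$, and $L$ acts trivially on the reduction of the disc. The $p^r$ translates of this component account for the whole genus. Lemma \ref{ends} applies.
\end{proof}

\begin{proposition}\label{generation}
If $G$ is a $p$-group, then $\Lambda(G)$ is generated by the classes $\tau_H$ with $H\le G$.
\end{proposition}

\begin{proof}
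Let $\Lambda'$ be the span of these classes. We use induction on $|G|$, and may assume $|G|>p$. By Proposition \ref{tau}(a), $\Lambda'$ contains the classes induced from proper subgroups and the images of all the $\iota_Z$. The last ramification group of a totally ramified cover meets the center. So by Proposition \ref{inflation}, $\Lambda'$ contains every local cover whose last upper jump is an integer prime to $p$.

\emph{Step 1.} Let $C$ be a component of a model of an HKG curve, with a single special point $y$. Suppose $Z$ acts nontrivially on $C$ and $C/Z$ is rational. We claim that $c(C,y)\in\Lambda'$, except possibly when $D_C=G$ and $N_C=1$.

This is clear if $D_C\ne G$. Suppose $N_C\ne1$. For large $j$ the last ramification group of $\Theta_j$ lies in $N_C$, which injects into $G/Z$. So the last upper jump of $\Theta_j$ is an upper jump of $\Theta_j/Z$. By Corollary \ref{degeneration}(a) for $\mathcal Y/Z$, it is an integer prime to $p$. Hence $c(C,y)=2[\Theta_j]-[\Theta_{2j}]\in\Lambda'$.

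\emph{Step 2.} Suppose $Z\le G\le\mathcal G$, and let $T$ be the local cover of $z^p-z=w\Phi(w)$ at infinity. In Lemma \ref{quadratic}, no non-rational component carries a faithful action of $G$. By Step 1 and Corollary \ref{degeneration}(c), $[T]\in\Lambda'$.

\emph{Step 3.} Let $T$ have inertia group $G$, and suppose its last upper jump $s$ is not an integer prime to $p$. Choose $Z\le G^s$. Let $n$ be the least integer that is prime to $p$ and greater than $s$, so that $n-s<2$. Let $Y_0$ be an HKG curve for $T$, over the line with coordinate $X$. It is not rational, since $s\ne1$.

Put $Y=Y_0*\pi X^n$. The local cover of $Y$ has level $n+1$, so it lies in $\Lambda'$. The stable model of $Y$ has $Y_0$ as a component. Since $Y/Z$ is the constant curve $Y_0/Z$, all other components of $\mathcal Y/Z$ are rational. So $Z$ stabilizes each non-rational component and acts nontrivially on it. Thus Lemma \ref{ends} applies, and Step 1 applies to the non-rational components other than $Y_0$. By Corollary \ref{degeneration}(c) and Theorem \ref{branch}(b), it remains to treat the local cover of a non-rational component $C\ne Y_0$ on which $G$ acts faithfully.

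Write $C$ as $z^p-z=F(w)$, with $F$ a polynomial of degree $m$ prime to $p$. The group $\bar G=G/Z$, of order $q$, acts on $w$ by translations. We have
\[(p-1)(m-1)=2g_C\le 2g_Y-2g_{Y_0}=(p-1)q(n-s),\]
so $m\le2q$.

Let $x=\prod_{a\in\bar G}(w-a)$. Each character $\chi\colon\bar G\to\F_p$ is the restriction of an additive polynomial $\xi_\chi(w)$ with $\xi_\chi^p-\xi_\chi=c_\chi x$ for a constant $c_\chi$. The cover $z^p-z=c_{\chi'}x\xi_\chi$ is Galois over the $x$-line, with extension class $\pm\chi\cup\chi'$. The Witt vector $(c_\chi x,0)$ gives a cover whose extension class is the Bockstein of $\chi$. Every element of $H^2(\bar G,\F_p)$ is a sum of cup products and one Bockstein. Therefore, up to Artin--Schreier equivalence,
\[F=F_1+F_2+f(x).\]
Here $F_1$ is a sum of products of two additive polynomials, $F_2$ is zero or comes from a Witt vector as above, and $f$ is zero or has degree $d$ prime to $p$.

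The polynomial $F_1$ is equivalent to one of the form $w\Phi_1(w)$, with $\Phi_1$ additive of degree at most $q$. An upper jump $v>1$ over the $x$-line corresponds to the jump $1+(v-1)q$ over the $w$-line. So a nonzero $F_2$ has jump $1+(p-1)q$, and $f(x)$ has jump $1+(d-1)q$ if $d>1$. These two numbers differ, and $m\le2q$. Hence $F_2=0$ and $\deg f\le2$.

It follows that $F$ is equivalent to $w\Phi(w)+cw$ with $\Phi$ additive. We have $\Phi\neq0$ because $C$ is not rational, so a translation of $w$ removes the term $cw$. Since $\bar G\neq1$, the degree of $\Phi$ is at least $p$. We are in the situation of Step 2.
\end{proof}

A \emph{Brauer relation} is a formal sum $\sum n_HH$ with $\sum n_H\Ind_H^G1=0$. The theorem of Tornehave and Bouc (\cite[Corollary 6.16]{Bo}; see also \cite[\S5]{BD}) says that for odd $p$ the Brauer relations of a $p$-group are generated by those inflated and induced from subquotients of two kinds:
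\begin{itemize}
\item $E\cong(\Z/p)^2$, with the relation $1-\sum_ZZ+pE$;
\item the Heisenberg group of order $p^3$, with the relations $N-NZ-N'+N'Z$, where $Z$ is the center and $N,N'$ are non-central of order $p$.
\end{itemize}

\begin{theorem}\label{localp}
If $G$ is a $p$-group, then $\Art$ is injective on $\Lambda(G)$.
\end{theorem}

\begin{proof}
Write a class in the kernel as $\sum n_H\tau_H$. Since $\tau_1=0$, we may arrange that $\sum n_H=0$, and then $\sum n_HH$ is a Brauer relation. So we must show that $H\mapsto\tau_H$ kills all Brauer relations. The coefficients of a relation sum to zero, so by Proposition \ref{tau}(a) this property is preserved by inflation. It is also preserved by induction. Proposition \ref{tau}(c) settles the first kind of relation, and hence proves the theorem for $(\Z/p)^2$.

For the second kind take $\Phi=w^p+\lambda w$, so that $\mathcal G$ is the Heisenberg group. Let $[T]$ be the constant class of the local cover. Choose a place above $\lambda=\infty$ and a component $C$ as in Lemma \ref{quadratic}. Then $D_C=N\times Z$ with $N=N_C$ of order $p$, and Corollary \ref{degeneration}(c) reads
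\[[T]-2\tau_{\mathcal G}=c(C,y)-2\tau_{NZ}.\]
We have $m_g(y)=3$ for $g\notin N$ and $m_g(y)=3-p$ for $1\ne g\in N$. So the right side is induced from a class in $\Lambda(NZ)$ with the same Artin character as $\tau_{NZ}-\tau_N$. By the case already proved,
\[[T]-2\tau_{\mathcal G}=\tau_{NZ}-\tau_N.\]

The polynomial $\Phi^*(w)/w=w^{p^2-1}+2\lambda^pw^{p-1}+1$ is separable and irreducible over $k(\lambda^p)$, hence irreducible over $k(\lambda)$. So every line in $\mathcal G/Z$ is the group $L$ for some place above $\infty$. The non-central subgroups of order $p$ in $NZ$ are conjugate in $\mathcal G$. Thus $\tau_{NZ}-\tau_N$ is the same for all non-central $N$ of order $p$.
\end{proof}

\subsection{Case of Local Covers with an Arbitrary Group}

Let $\Lambda_p(G)\subset\Lambda(G)$ be spanned by the local covers whose inertia group is a $p$-group. In this subsection $\equiv$ denotes congruence modulo $\Lambda_p(G)$.

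\begin{proposition}\label{tame}
If $T$ and $T'$ have the same tame class, then $[T]\equiv[T']$.
\end{proposition}

\begin{proof}
Let $I=P\rtimes M$, and let $M$ act on $\A^1=\spec\kappa[\xi]$ by scalars, with faithful tangent character $\psi$ at infinity. In this proof all torsors are $M$-equivariant.

We will use the following lifting property. Let $P'\le P$ be normal in $I$. A $P/P'$-torsor over an affine scheme lifts to a $P$-torsor, and the lift can be prescribed on an $M$-stable closed subscheme. Indeed, by induction we may assume that $P'$ is elementary abelian and central in $P$. Then $H^2(-,P')$ vanishes, restriction is surjective on $H^1(-,P')$, and taking $M$-invariants is exact. The same induction shows that connected $P$-torsors over $\A^1$ exist: if $P'$ is also $M$-irreducible, a connected $P/P'$-torsor has infinitely many lifts, and only finitely many are disconnected.

Consider a $P$-torsor over $\A^1\times\spec\kappa[\pi]$ with the following properties. Its geometric generic fiber is connected, with HKG curve $Y$. Its fiber at $\pi=0$ has a component $Y_0$ with stabilizer $I'=P'M$. The curve $Y/P'$ is rational.

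Take a model of $Y$ that contains the completion of $Y_0$ as a component, and in which infinity specializes to a point $y_0$ of a rational component $C_1$ with one node. Its dual graph is a tree. Let $C_1,\dots,C_{r+1}=Y_0$ be the path from $C_1$ to $Y_0$, and put $y_j=C_j\cap C_{j+1}$. For $j\le r$ the group $P'$ fixes the two points $y_{j-1},y_j$ of $C_j$. Since $C_j$ has $p$-rank $0$, the group $P'$ acts trivially on it. As $Y/P'$ is rational, so is $C_j$.

A nontrivial element of $M$ fixes only $y_{j-1}$ and $y_j$ on $C_j$. Therefore the special points outside the $D_{C_j}$-orbits of these two points have $p$-groups as stabilizers, and their classes lie in $\Lambda_p(G)$. We draw two conclusions.

First let $I'=I$. Theorem \ref{branch}(c) at $y_j$ gives $c(C_{j+1},y_j)\equiv c(C_j,y_{j-1})$. By Theorem \ref{branch}(b), the local covers of $Y$ and $Y_0$ at infinity are congruent. By the lifting property, any two HKG curves with tame pair $(I,\psi)$ are the fibers at $\pi=0$ and $\pi=1$ of one torsor. So the congruence class of a local cover depends only on its tame pair.

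Now let $(I,\theta)$ and $I'$ be as in \eqref{move}, choose $M\le I'$, and put $\psi=\theta^{-1}$ and $q=|\F_\theta|$. Lift the $P/P'$-torsor $z^q-z=\pi\xi$ to a $P$-torsor whose fiber at $\pi=0$ is induced from a connected $P'$-torsor. Its generic monodromy group contains $P'$ and surjects onto $P/P'$, so it has the properties listed above. For $2\le j\le r$ the group $D_{C_j}$ fixes $y_{j-1}$, and Theorem \ref{branch}(c) gives $c(C_{j-1},y_{j-1})\equiv c(C_j,y_j)$. Hence $c(C_1,y_1)\equiv c(C_r,y_r)$.

The stabilizers of $y_1$ and $y_r$ are $I$ and $I'$. The characters of $M$ at its two fixed points on a line are inverse to each other, and so are its characters on the two branches at a node. So $M$ acts on the tangent line of $C_j$ at $y_j$ by $\psi^{-1}=\theta$. By Theorem \ref{branch}(a), some local covers with tame pairs $(I,\theta)$ and $(I',\theta|_{I'})$ are congruent.
\end{proof}

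\begin{theorem}\label{local}
For every finite group $G$, the map $(\Art,\tc)$ is injective on $\Lambda(G)$.
\end{theorem}

\begin{proof}
Let $\alpha$ be in the kernel. By Proposition \ref{tame}, $\alpha=\Ind_S^G\beta$ for a Sylow $p$-subgroup $S$ and some $\beta\in\Lambda(S)$. By Artin's induction theorem and Theorem \ref{localp}, $|S|\beta$ is an integral combination of classes $\tau_H$ with $H\neq1$ cyclic. The Artin characters on $G$ of these classes are linearly independent when $H$ is taken up to conjugacy in $G$. Hence $|S|\alpha=0$.

By Dress's description of the idempotents of the Burnside ring localized at $p$ \cite{Dr}, there is an integral combination $\sum n_P\,G/P$, over $p$-subgroups $P$, whose restriction to $S$ is $n$ times the one-point set, with $p\nmid n$. Frobenius reciprocity gives $n\alpha=\sum n_P\Ind_P^G\Res_P^G\alpha$. The Artin character of $\Res_P^G\alpha$ agrees with that of $\alpha$ away from the identity, so it is zero. By Theorem \ref{localp}, $n\alpha=0$. Thus $\alpha=0$.
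\end{proof}

\subsection{Case of Projective Curves}

Let $\mathcal K(G)$ be the kernel of $\loc\colon\Gamma(G)\to\Lambda(G)$. With induction, restriction and conjugation, $\Gamma$, $\Lambda$ and $\mathcal K$ are Mackey functors. Write $T_x$ for the local cover of $Y$ above $x\in Y/G$.

\begin{lemma}\label{locality}
Let $\phi$ be a homomorphism on $\Gamma(G)$ or $\Gamma_0(G)$ of the form $\phi[Y]=\sum_x\phi_0(T_x)$. Suppose $\phi_0$ vanishes on the trivial torsor and is invariant under isomorphisms, changes of parameter and extensions of $\kappa$. Then $\phi$ factors through $\loc$.
\end{lemma}

\begin{proof}
By the local-global principle, any deformation of a local cover extends to a deformation of its HKG curve that is constant at the remaining branch point, if there is one. So $\phi_0$ respects the relations of $\Lambda(G)$.
\end{proof}

\begin{proposition}\label{globalp}
If $G$ is a $p$-group, then $\loc$ is injective on $\Gamma(G)$ and on $\Gamma_0(G)$.
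\end{proposition}

\begin{proof}
Fix local covers $T_1,\dots,T_n$, with $n\ge1$. Let $X$ be a connected nodal curve with a set $\Sigma$ of $n$ smooth points and a formal parameter at each. Let $\mathcal H(X)$ be the set of $G$-torsors over $X\setminus\Sigma$ together with isomorphisms of their germs with the $T_j$. These objects have no automorphisms. We have $H^2_c(X\setminus\Sigma,\F_p)=0$ and $\dim H^1_c(X\setminus\Sigma,\F_p)=\sigma+n-1$, where $\sigma=\dim H^1(X,\F_p)$. Induction along a central series gives
\[|\mathcal H(X)|=|G|^{\sigma+n-1}\]
(compare \cite{Ha}). A deformation of $X$ with its points and parameters gives a map from $\mathcal H(X)$ to the set $\mathcal H$ of the geometric generic fiber. This map preserves classes in $\Gamma(G)$. It is injective, since an isomorphism of generic fibers extends to the normal total spaces.

By Krasner's lemma only a finite jet of each parameter matters. Smooth pointed curves of genus $\gamma$ with such jets form an irreducible stack. Its generic point specializes to any given smooth $X$. It also specializes to a nodal curve $X_0$ whose components are rational and carry at most one point of $\Sigma$ each. For $X_0$ we have $\sigma=\gamma$, so the injection is a bijection.

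Hence every $Y\in\mathcal H(X)$ has the class of a cover of $X_0$. This class is $\sum_j\phi_0(T_j)$, where $\phi_0(T)$ is the class of a cover of $\PP^1$ that is unramified outside one point and has local cover $T$ there. The case $\gamma=0$, $n=1$ of the argument shows that $\phi_0(T)$ is well defined. By Lemma \ref{locality}, the identity of $\Gamma(G)$ factors through $\loc$. For $\gamma=0$ the whole argument takes place in $\Gamma_0(G)$.
\end{proof}

The next two statements, and their proofs, also hold in characteristic $0$. For a $G$-cover $Y\to X$ with $X$ connected, and a finite separable map $f$ from a possibly disconnected smooth curve to $X$, let $f^*Y$ be the normalized pullback.

\begin{lemma}\label{moving}
If $f_0\colon X_0\to X$ and $f_1\colon X_1\to X$ have the same degree and isomorphic completions above each branch point of $Y$, then $[f_0^*Y]=[f_1^*Y]$.
\end{lemma}

\begin{proof}
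Let $\Sigma$ consist of the branch points and one more point, above which both maps are \'etale. The completed algebras above $\Sigma$ are monogenic. By weak approximation there are functions on $X_0$ and $X_1$ that generate them and whose characteristic polynomials $F_0,F_1\in\kappa(X)[z]$ agree to high order along $\Sigma$. By Newton's lemma, $F_t=(1-t)F_0+tF_1$ defines a family of covers whose completions along $\Sigma$ are constant.

Normalize $X\times\spec\kappa[[t]]$ in the algebra defined by $F_t$. After a finite base change and normalization, this surface has a semistable modification that is an isomorphism over its smooth locus \cite{Te}. The normalized pullback of $Y$ is then a family of nodal $G$-curves. The normalization of its special fiber consists of $f_0^*Y$ and of trivial covers, which lie over the components contracted to points of $X\setminus\Sigma$. So $[f_0^*Y]$ is the class of the generic member of the pencil. The same holds at $t=1$.
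\end{proof}

\begin{proposition}\label{cohomological}
For $H\le G$, the map $\Ind_H^G\Res_H^G$ acts on $\mathcal K(G)$ as multiplication by $[G:H]$.
\end{proposition}

\begin{proof}
Let $x\in X$, and let $L$ be a separable extension of degree $n$ of the completed function field $K_x$. Choose $f$ of degree $n$ with completion $L$ at $x$, split above the other branch points. Put $\Delta(Y,x,L)=[f^*Y]-n[Y]$. By Lemma \ref{moving} this does not depend on $f$, and it vanishes if $x$ is not a branch point. Applying the lemma to disjoint unions gives, for every $f\colon X_1\to X$,
\begin{equation}\label{pullback}
[f^*Y]-(\deg f)[Y]=\sum_{x_1\in X_1}\Delta(Y,f(x_1),K_{x_1}).
\end{equation}

Suppose $g\colon X''\to X$ is \'etale at a point $x''$ above $x$. Choose a cover $f$ of $X''$ with completion $L$ at $x''$, split at the other points above the branch locus of $Y$. Comparing \eqref{pullback} for $g$ and for $g\circ f$ gives $\Delta(g^*Y,x'',L)=\Delta(Y,x,L)$.

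If two pointed covers have isomorphic germs, then by Krasner's lemma they become isomorphic over a common \'etale neighborhood. So the sum of the $\Delta(Y,x,L)$, over the factors $L$ of $T_x/H$, depends only on $T_x$. Call it $\phi_0(T_x)$. The curve $\Ind\Res Y=G/H\times Y$ is the pullback of $Y$ along $Y/H\to X$. By \eqref{pullback},
\[\Ind\Res[Y]-[G:H][Y]=\sum_x\phi_0(T_x).\]
Now apply Lemma \ref{locality}.
\end{proof}

\begin{theorem}\label{kernel}
$\mathcal K(G)\cong B_0(G)_{p'}$.
\end{theorem}

\begin{proof}
Let $\mathcal K_{\mathbb C}$ be the analogous functor over $\mathbb C$. We first recall why $\mathcal K_{\mathbb C}(G)\cong B_0(G)$. The invariant $\varepsilon$ of \cite[\S2]{CLP}, formed with all nontrivial conjugacy classes, is additive under $\#$ and unchanged by trivial handles. For two curves with the same local monodromies its values differ by an element of $B_0(G)$, and unramified covers realize every element. By \cite[\S3]{CLP}, two curves in which every class occurs, with the same local monodromies and the same $\varepsilon$, become equivalent up to $\operatorname{Aut}(G)$ after adding handles. Given $Y$ and $Y'$, we apply this to $Y\#A$ and $Y'\#A$, where $A$ is chosen so that every class occurs and the component of $Y\#A$ is fixed by $\operatorname{Aut}(G)$. So $\varepsilon$ gives the stated isomorphism.

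Since $\Gamma(1)=0$, Proposition \ref{cohomological} shows that $|G|$ kills $\mathcal K(G)$. The stable element argument of Cartan and Eilenberg uses only the Mackey formula and that proposition. For each prime $l$, it identifies the $l$-part of $\mathcal K(G)$ with $\varprojlim\mathcal K(H)$, where the limit is over the $l$-subgroups $H$ with restrictions and conjugations. The same holds for $\mathcal K_{\mathbb C}$.

For $l=p$ the limit vanishes, by Proposition \ref{globalp}. Let $l\ne p$. Then $\mathcal M_g(H)$, for $g\geq2$, is fiberwise dense in a smooth proper stack over $\Z[1/l]$ \cite{ACV}. So lifting to characteristic $0$ identifies its components over $k$ with those over $\mathbb C$. This respects connected sums, handles, local monodromies, restriction and conjugation. Hence $\mathcal K(H)\cong\mathcal K_{\mathbb C}(H)$ compatibly, and the $l$-parts of $\mathcal K(G)$ and $B_0(G)$ are isomorphic.
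\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{mainp}]
By the Lefschetz formula, the $G$-module $H^1(Y,\mathbb Q_\ell)$ carries the same information as the genus of $Y$ together with $\Art(\loc[Y])$. So the stated conditions are necessary, by Lemmas \ref{invariants} and \ref{stable}.

If they hold, Theorem \ref{local} gives $[Y]-[Y']\in\mathcal K(G)$. Let $b(Y,Y')$ be its image under Theorem \ref{kernel}. By Lemma \ref{stable}, it vanishes exactly when $Y$ and $Y'$ are stably equivalent. Every element of $\mathcal K(G)$ is a difference of connected $G$-curves. By the Riemann--Hurwitz formula their genera differ by a multiple of $|G|$, so the operation $+$ makes them equal. Thus every value of $b$ occurs.

If $G$ is a $p$-group and $Y,Y'$ are covers of $\PP^1$, then Theorem \ref{localp} and Proposition \ref{globalp} give $[Y]=[Y']$ in $\Gamma_0(G)$. Lemma \ref{stable} provides $A$.
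\end{proof}

\section{Proof of the technical result}\label{sectech}

We now prove Theorem \ref{branch}. Nothing from \S\ref{secconn} is used.

\subsection{Local Coordinates}

The special fiber of $\mathcal Y/G$ is a tree of lines. A \emph{coordinate for $C$} is a coordinate on $\PP^1_K$ whose reduction identifies the image of $C$ with $\PP^1_\kappa$. Let $y\in C$ be special, and put $H=G_y$.

If $y$ is a node, where $C$ meets $C'$, choose coordinates $U$ for $C$ and $V$ for $C'$ that vanish at the image of $y$ and satisfy $UV=\pi^n$. The completed local ring at $y$ is $R[[u,v]]/(uv-\pi^{n/|H|})$. If $y$ is marked, let $U$ vanish at the branch point; the completed local ring is then $R[[u]]$. In both cases we may take $U$ to be $u^{|H|}$ times a unit.

An element $1\ne g\in H$ has no fixed point on the corresponding open annulus or punctured disc. Therefore
\begin{equation}\label{monomial}
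gu-u=\pi^{b_g}u^{m_g(y)}\cdot\text{unit}.
\end{equation}
Here $b_g$ is the order of vanishing of $g-1$ along $C$, so it does not depend on $y$, and it is positive exactly when $g\in N_C$.

If $g\neq1$ fixes a non-special point of $C$, with local parameter $w$, then in the same way $gw-w$ is a positive power of $\pi$ times a unit. So $g\in N_C$. For $1\neq g\in N_C$, the operator $\pi^{-b_g}(g-1)$ induces a rational vector field on $C$ with divisor $\sum m_g(y)\,y$. This proves the assertions about $b_g$ and $m_g$ in part (a). In particular, if $C$ is rational, then
\begin{equation}\label{two}
\sum_{gy=y}m_g(y)=2\qquad(1\ne g\in D_C).
\end{equation}

At a node we have $gv/v=(gu/u)^{-1}$. So the corresponding numbers for $C'$ are
\begin{equation}\label{otherside}
m'_g(y)=2-m_g(y),\qquad b'_g=b_g+(m_g(y)-1)n/|H|.
\end{equation}
Put $d_C=\sum_{1\ne g\in N_C}b_g$ and $\delta(C,y)=|H|^{-1}\sum_{1\ne g\in H}m_g(y)$.

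\subsection{Arcs}

An \emph{arc} assigns a nonzero element of $x\kappa'[[x]]$ to $\pi$ and an element of $\kappa'((x))$ to a coordinate. It defines a map $\spec\kappa'((x))\to\PP^1_K$. If the map misses the branch points, the pullback of $Y$ is a local $G$-cover. We use two kinds of arcs.

An arc is \emph{general for $C$} if $\ord\pi=Q$ and $W-a$ has a simple zero, where $W$ is a coordinate for $C$ and $a\in\kappa'$ is not the image of a special point. Above it, in $\kappa'[[\pi,w]]$, we find the curve on which $\pi$ equals a power series of order $Q$ in $W-a$. This curve is smooth with parameter $w$, its stabilizer is $N_C$, and $\ord_w\pi=Q|N_C|$. So $\delta=Qd_C$. Any two general arcs lie on a line of arcs, almost all of which are general. By Lemma \ref{diff}(b) they have the same class $\nu_C$.

An arc has \emph{type $(j,j')$ at $(C,y)$} if
\[\ord U=1+nQj',\qquad\ord\pi=Q(j+j'),\]
where $j\ge1$ and $j'\ge0$. If $y$ is marked we require $j'=0$. At a node, $\ord V=nQj-1>0$, so in both cases the arc passes through the image of $y$. Since $\ord U\equiv1\pmod Q$, the pullback has inertia group $H$, and the order of $u$ on it equals $\ord_xU$. It follows that the tangent character is that of $C$ at $y$, and that $i(g)=1+\ord(gu/u-1)$. By \eqref{monomial} and \eqref{otherside},
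\begin{equation}\label{arcs}
i(g)=m_g(y)+Q|H|(jb_g+j'b'_g),\qquad\delta=\delta(C,y)+Q(jd_C+j'd_{C'}).
\end{equation}
By Lemma \ref{diff}(b), the class depends only on the type. Denote it by $[j,j']$.

Consider the family
\[\pi=x^{Q(j+j')}(x-t)^Q,\qquad U=x^{1+nQj'}.\]
Its special fiber has type $(j+1,j')$. Its generic fiber has type $(j,j')$ at $x=0$. At $x=t$ it is general for $C$, because $U(t)$ is transcendental over $\kappa$ and $U'(t)\ne0$. By \eqref{arcs} and Lemma \ref{diff}(a), $[j+1,j']=[j,j']+\nu_C$. At a node, the same $\pi$ with $V=x^{nQj-1}$ gives $[j,j'+1]=[j,j']+\nu_{C'}$. So there is a class $c(C,y)$ with
\begin{equation}\label{linear}
[j,j']=c(C,y)+j\nu_C+j'\nu_{C'}.
\end{equation}
Let $\Theta_j$ be the pullback along an arc of type $(j,0)$. This proves part (a).

The arcs of type $(j,0)$ depend only on $(C,y)$, and not on $U$ or on the rest of the model. After an extension of $K$ of degree $e$, an arc of type $(j,0)$ gives an arc of type $(ej,0)$ for the old model. So $c(C,y)=2[j,0]-[2j,0]$ has the stated invariance.

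\subsection{Marked Points and Separable Components}

Let $y$ be marked, and let $T$ be the local cover of $Y$ there. By \eqref{monomial}, $\delta(T)=\delta(C,y)$. Take $U=x$ and $\pi=(x-t)^Q$. The special fiber has type $(1,0)$, and the generic fiber is general for $C$ at $x=t$.

The local cover at $x=0$ is the member $s=1$ of the family $U=x$, $\pi=(sx-t)^Q$ over $\overline{\kappa((t))}$. The member $s=0$ is a base change of $T$. An Eisenstein equation for $T$ over $K[[U]]$ remains Eisenstein for every $s$, and its discriminant keeps its order. By Lemma \ref{diff}(b), all members have class $[T]$. Lemma \ref{diff}(a) now gives $[1,0]=[T]+\nu_C$, so $c(C,y)=[T]$.

Now suppose $N_C=1$, so that $\nu_C=0$ and $d_C=0$. By \eqref{monomial}, the cover is \'etale near $y$ wherever $U\ne0$. So $U=x$, $\pi=tx^Q$ defines a torsor over $\kappa[[t,x]][1/x]$. Its special fiber is the local cover of $C$ at $y$, and its generic fiber has type $(1,0)$. Both have $\delta=\delta(C,y)$. This proves part (b).

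\subsection{Rational Components}

In the situation of part (c), choose coordinates $U$ for $C'$ and $V$ for $C$ at $y_0$, with $UV=\pi^n$. Put $W=1/V$, and let $a_j\in\kappa$ be the value of $W$ at the image of $y_j$. In $\kappa[[t,x]]$ put $\mu=(x-t)^Q$ and $h_j=x-a_j\mu^n$. Consider the family
\[W=\frac{x}{\mu^n},\qquad\pi=\mu\prod_{j=1}^rh_j^Q,\qquad\text{so that}\quad U=x\prod_{j=1}^rh_j^{nQ}.\]

It misses the branch points wherever $\pi\ne0$. Indeed, let $W=b$ be a finite branch point. If $b\in R$, then $b\equiv a_j\pmod\pi$ for some $j$, and $W-b$ is $h_j/\mu^n$ times a unit. Otherwise $1/b\in\pi^nR$, and $1-W/b$ is a unit because it is $1$ modulo $U$. So we obtain a $G$-torsor over $\kappa[[t,x]][1/\pi]$.

Its special fiber has type $(1,r)$ at $(C',y_0)$. On the generic fiber, $\pi$ vanishes at $x=t$ and at the unique zero of each $h_j$ in the open unit disc. These $r+1$ points are distinct. At $x=t$ we have $U=t^{1+nQr}$ and $dU/dx\ne0$, so the arc is general for $C'$. At the zero of $h_j$, the function $W-a_j=h_j/\mu^n$ has a simple zero, so the arc has type $(1,0)$ at $(C,y_j)$.

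By \eqref{two} and \eqref{otherside}, for $1\ne g\in D_C$ the number $m'_g(y_0)$ is the sum of the $m_g(y)$ over the special points $y\ne y_0$ fixed by $g$. Summing over $g$ and dividing by $|D_C|$ gives $\delta(C',y_0)=\sum_j\delta(C,y_j)$. By \eqref{arcs}, equality therefore holds in Lemma \ref{diff}(a). With \eqref{linear} we get
\[c(C',y_0)+\nu_{C'}+r\nu_C=\nu_{C'}+\sum_{j=1}^r\big(c(C,y_j)+\nu_C\big).\]
This is part (c), and Theorem \ref{branch} is proved.

\end{document}
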